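\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Pro}{{\mathbb{P}}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\Lh}{{\mathcal L}}
\newcommand{\Rh}{{\mathcal R}}
\newcommand{\Kh}{{\mathcal K}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\ch}{\mathrm{ch}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Algebraic structures on symplectic bundles in the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a projective variety of dimension $n$ every class of rank at least $n$ in the symplectic Grothendieck-Witt group is the class of a symplectic vector bundle. In particular, every topological symplectic bundle of rank at least $n$ on $\Pro^n$ is algebraic. For even $n$, this solves the algebraization problem for symplectic bundles on $\Pro^n$ in the whole stable range. For odd $n$, the stable range also contains the rank $n-1$. There we obtain a partial solution which covers a positive proportion of all topological types.
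\end{abstract}

\maketitle

\section{Introduction}

A classical problem in algebraic geometry asks which topological bundles on a complex projective variety carry an algebraic structure. Let us recall three cases in which the answer is known. On a smooth projective surface, Schwarzenberger \cite{schwarzenberger} showed that the only condition on a vector bundle is that its first Chern class be algebraic. On $\Pro^3$, Atiyah and Rees \cite{ar} found that a bundle of rank two with even first Chern class has a secondary invariant with values in $\Z/2$, and that the bundles of Horrocks \cite{horrocks} realize all topological types of rank two. B\u{a}nic\u{a} and Putinar \cite{bp} extended this result to projective threefolds. We refer to \cite{oss} for the history of the problem on projective spaces, and to \cite{afh} and \cite{abh} for the affine case, where motivic homotopy theory is available.

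A bundle of rank two with trivialized determinant is the same thing as a symplectic bundle of rank two, and the invariant of Atiyah and Rees comes from symplectic $K$-theory. From this point of view, their theorem is the first case of a problem which can be posed in every dimension. Let $X$ be a smooth connected projective complex variety of dimension $n$. Let $\Symp_{2r}(X)$ and $\Symp^{\mathrm{top}}_{2r}(X)$ be the sets of isomorphism classes of algebraic and of topological symplectic bundles of rank $2r$, where ranks are always counted over $\C$. Passing to stable classes gives a commutative diagram
\begin{equation}\label{square}
\xymatrix{
\Symp_{2r}(X) \ar[r] \ar[d] & GW^-(X)_{2r} \ar[d] \\
\Symp^{\mathrm{top}}_{2r}(X) \ar[r] & KSp^0(X)_{2r}.}
\end{equation}
On the right we have the classes of rank $2r$ in the symplectic Grothendieck-Witt group and in topological symplectic $K$-theory. The lower map is bijective in the \emph{stable range} $2r \ge n-1$. Thus it is natural to ask whether the upper map is surjective in this range, and whether the left hand map is surjective for $X=\Pro^n$.

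In this paper we answer both questions affirmatively for $2r \ge n$. Theorem \ref{mainthm} says that the upper map in \eqref{square} is then surjective. It holds for every connected projective scheme over an infinite field and for forms with values in any line bundle. Consequently, a topological symplectic bundle of rank at least $n$ is algebraic if and only if its stable class is algebraic. On projective spaces, flag varieties and other cellular varieties this condition is always satisfied (Corollary \ref{topcor}). The upper map is never surjective for $2r \le n-2$. Hence for even $n$ our result is optimal and covers the whole stable range.

For odd $n$, there remains the rank $n-1$. This lies below the stable range for the underlying complex vector bundles. The standard algebraic examples on $\Pro^n$ are the generalized null correlation bundles (see \cite{ein}) and the instanton bundles of Okonek and Spindler \cite{os}. In Theorem \ref{corankthm} we describe an explicit open cone and show that all topological symplectic bundles of rank $n-1$ on $\Pro^n$ whose Chern character lies far enough inside this cone are algebraic. They form a positive proportion of all topological types, and there is no restriction on the secondary invariant. For example, on $\Pro^5$, every topological symplectic bundle of rank four with given $c_2$ and sufficiently large $c_4$ is algebraic. We do not settle the case of rank $n-1$ completely. In particular, for $n \ge 5$ we do not know what happens outside the cone.

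Let us explain the method. The geometric tool is the classical reduction $W \mapsto F^{\perp}/F$ along an isotropic subbundle. It allows us to exchange one hyperbolic plane for another without changing the rank, provided that the plane we remove is sufficiently twisted. The difficulty is that each exchange makes the bundle more complicated, so that the next exchange must take place at a larger scale. We observe that it suffices to increase the scale by a factor of four. This turns the problem into a system of equations of Prouhet-Tarry-Escott type whose unknowns are required to grow geometrically, and we solve this system by an explicit identity. In rank $n-1$, we use instead a weighted version of the 't Hooft bundles of Ottaviani \cite{ottaviani} (see also \cite{chms}), together with the finite differences which are familiar from the easier Waring problem \cite{wright}. \\

The paper is organized as follows. In the second section we prove the two arithmetic statements we need. In the third section we discuss symplectic reduction and construct the bundles. In the last section we recall the topological classification and prove the main results.

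\section{Moments of integral measures}

The classes we are going to construct depend polynomially on certain twists. In this section we solve the resulting Diophantine problems. We fix an integer $n \ge 1$.

\subsection{The lattice of moments}

For $a \in \Z$, let $\delta_a$ denote evaluation at $a$, considered as a linear form on the space of rational polynomials of degree at most $n$ in a variable $x$. Let $\Lambda$ be the abelian group generated by all the $\delta_a$. An element $\lambda \in \Lambda$ is determined by its \emph{moments} $\lambda(x^i)$ for $0 \le i \le n$. We write $\Lambda_0$ for the subgroup on which $\lambda(1)=0$. It is generated by the elements $\delta_a - \delta_0$.

The assignment $t^a \mapsto \delta_a$ induces an isomorphism
\begin{equation}\label{Lambda}
\Z[t,t^{-1}]/(t-1)^{n+1} \cong \Lambda.
\end{equation}
Indeed, $(t-1)^i$ corresponds to the $i$th finite difference at $0$, and for $0\le i \le n$ these differences are dual to the polynomials $\binom{x}{i}$. In particular, $\Lambda$ is free, and the coordinates of $\lambda$ in this basis are the integers $\lambda\big(\binom{x}{i}\big)$.

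For an integer $s$, let $\psi_s$ be the endomorphism of $\Lambda_0$ induced by $\delta_a \mapsto \delta_{sa}$. It multiplies the $i$th moment by $s^i$. The coordinates of $\delta_{sa}-\delta_0$ are the numbers $\binom{sa}{i}$ for $1 \le i \le n$. Hence we have
\begin{equation}\label{psidiv}
\psi_s(\Lambda_0) \subset N\Lambda_0 \quad \text{whenever $N \cdot n!$ divides $s$.}
\end{equation}

\subsection{Separated sequences}

\begin{defn}
A finite sequence of pairs of positive integers $(\alpha_j, \gamma_j)$ is \emph{separated} if, for all $j$,
\[
\min(\alpha_{j+1}, \gamma_{j+1}) \ge 4 \max(\alpha_j, \gamma_j).
\]
\end{defn}

\begin{prop}\label{separated}
For every $\lambda \in \Lambda_0$ and every $M$, there is a separated sequence, all of whose entries are at least $M$, such that
\[
\lambda = \sum_j (\delta_{\alpha_j} - \delta_{\gamma_j}).
\]
\end{prop}
\begin{proof}
Let $G \subset \Lambda_0$ be the set of elements which have such a representation for every $M$. We can interchange $\alpha_j$ and $\gamma_j$, and we can continue a separated sequence by another one with sufficiently large entries. Hence $G$ is a subgroup.

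Let $(k_1,l_1), \ldots, (k_m,l_m)$ be the pairs of positive integers with $k+l \le n$. We choose integers $y_1, \ldots, y_m$ such that
\begin{equation}\label{growth}
y_i \ge 5 \prod_{j<i} y_j^{l_j} \quad \text{for all $i$.}
\end{equation}
For a subset $I \subset \{1, \ldots, m\}$, we set
\[
c_I = \prod_{i \in I} y_i^{l_i}, \qquad s_I = \prod_{i \notin I} y_i^{k_i}, \qquad \varepsilon_I = (-1)^{m-|I|}.
\]
Then we have
\begin{equation}\label{product}
\sum_I \varepsilon_I \, c_I^k \, s_I^l = \prod_{i=1}^m \left(y_i^{l_ik} - y_i^{k_il}\right).
\end{equation}
The $i$th factor vanishes for $(k,l)=(k_i,l_i)$. Thus \eqref{product} is zero whenever $k,l \ge 1$ and $k+l \le n$.

Now we fix $a\in \Z$ and consider, for $T \in \Z$, the element
\[
\mu_T = \sum_I \varepsilon_I \, (\delta_{c_IT + s_Ia} - \delta_{c_IT}) \in \Lambda_0.
\]
For $1 \le d \le n$, its $d$th moment is
\[
\mu_T(x^d) = \sum_{l=1}^d \binom{d}{l} T^{d-l} a^l \sum_I \varepsilon_I \, c_I^{d-l} s_I^l.
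\]
By \eqref{product}, only the term with $l=d$ survives. Hence $\mu_T$ is independent of $T$, and
\[
\mu_T = \mu_0 = D_y(\delta_a - \delta_0), \quad \text{where} \quad D_y = \prod_{i=1}^m \big(1 - \psi_{y_i^{k_i}}\big).
\]
By \eqref{growth}, any two of the numbers $c_I$ differ by a factor of at least five. For large $T$, the pairs $(c_IT+s_Ia, c_IT)$, ordered by the size of $c_I$, therefore form a separated sequence with arbitrarily large entries. After interchanging the two entries of each pair with $\varepsilon_I=-1$, this sequence represents $\mu_T$. Since $a$ was arbitrary, we have shown that $D_y(\Lambda_0) \subset G$.

The operator $D_y$ multiplies the $d$th moment by $\prod_i (1-y_i^{k_id})$, which is nonzero for $d \ge 1$. Hence $G$ has finite index $N$ in $\Lambda_0$. We now make a second choice of the $y_i$ which satisfies \eqref{growth} and for which every $y_i$ is divisible by $N \cdot n!$. By \eqref{psidiv}, we then have $\lambda - D_y\lambda \in N\Lambda_0 \subset G$ for every $\lambda \in \Lambda_0$. Since $D_y\lambda \in G$, we conclude that $G = \Lambda_0$.
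\end{proof}

\subsection{Switching finite differences}

In rank $n-1$ we will not be free to choose signs. We therefore set aside a small supply of terms in advance, and later replace some of them by others. For a finite multiset $S$ of integers, we write $\delta_S = \sum_{d \in S} \delta_d$.

\begin{prop}\label{switching}
There is a constant $C$, depending only on $n$, with the following property. For every real number $M \ge 1$, there is a finite multiset $S$ of nonnegative integers with $\sum_{d \in S} d \le CM$ such that every $\lambda \in \Lambda_0$ with
\[
|\lambda(x^i)| \le M^i \quad \text{for $1 \le i \le n$}
\]
is of the form $\delta_{S'} - \delta_S$ for a multiset $S'$ of integers in $[0,CM]$ with $|S'|=|S|$.
\end{prop}
\begin{proof}
For $1 \le i \le n$ and $e \ge 0$, we choose powers of two $t_1, \ldots, t_i$ with product $2^e$ and with $1\le t_j \le 2^{1+e/i}$. Let
\[
\sigma_{i,e} = \sum_{J \subset \{1, \ldots, i\}} (-1)^{i-|J|} \, \delta_{t_J}, \qquad t_J = \sum_{j \in J} t_j,
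\]
be the corresponding iterated difference. Separating the signs, we write it as $\delta_{S^+_{i,e}} - \delta_{S^-_{i,e}}$. Both multisets have $2^{i-1}$ elements, all of which lie in $[0, 2n \cdot 2^{e/i}]$. We have $\sigma_{i,e}(x^m)=0$ for $m<i$ and $\sigma_{i,e}(x^i) = i!\,2^e$. Moreover, there is a constant $C'$, depending only on $n$, such that
\begin{equation}\label{sideeffect}
|\sigma_{i,e}(x^m)| \le C'\, 2^{em/i} \quad \text{for $1 \le m \le n$.}
\end{equation}

We set $\lambda_1 = \lambda$ and $C_1=1$. Suppose that $\lambda_i\in \Lambda_0$ vanishes on the polynomials of degree less than $i$ and satisfies $|\lambda_i(x^m)| \le (C_iM)^m$ for $1\le m\le n$. Then $\lambda_i(x^i)/i! = \lambda_i\big(\binom{x}{i}\big)$ is an integer. We write it as $\epsilon_i \sum_{e \in E_i} 2^e$, where $\epsilon_i=\pm 1$ and $E_i$ is a set of exponents with $2^e \le (C_iM)^i$. The element
\[
\lambda_{i+1} = \lambda_i - \epsilon_i \sum_{e \in E_i} \sigma_{i,e}
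\]
vanishes on the polynomials of degree at most $i$. Summing the geometric series given by \eqref{sideeffect}, we see that $|\lambda_{i+1}(x^m)| \le (C_{i+1}M)^m$ for a constant $C_{i+1}$ which depends only on $n$ and $C_i$. After $n$ steps we reach $\lambda_{n+1}=0$, that is,
\[
\lambda = \sum_{i=1}^n \epsilon_i \sum_{e \in E_i} \sigma_{i,e}.
\]

Let $S$ be the union, with multiplicities, of all the $S^+_{i,e}$ and $S^-_{i,e}$ with $2^e \le (C_iM)^i$. It does not depend on $\lambda$, and a further geometric series shows that the sum of its elements is at most $CM$ for a suitable $C$. We obtain $S'$ from $S$ as follows. For each $i$ and each $e \in E_i$, we replace $S^-_{i,e}$ by a second copy of $S^+_{i,e}$ if $\epsilon_i=1$, and we replace $S^+_{i,e}$ by a second copy of $S^-_{i,e}$ if $\epsilon_i=-1$.
\end{proof}

\section{Symplectic reduction}

In this section we construct symplectic bundles whose classes are under control. Let $X$ be a connected projective scheme of dimension $n \ge 1$ over an infinite field, with a very ample line bundle $\Oh(1)$. Let $\Lh$ be a line bundle on $X$. We will use the standard fact that a globally generated vector bundle of rank greater than $n$ on $X$ has a nowhere vanishing section.

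\subsection{The Grothendieck-Witt group}

A \emph{symplectic bundle} is a vector bundle $V$ with a perfect alternating pairing $V \times V \to \Lh$. A subbundle $F \subset V$ is \emph{isotropic} if $F \subset F^{\perp}$. In this case $F^{\perp}/F$ is again a symplectic bundle. Every line subbundle is isotropic. For a vector bundle $F$, let
\[
H(F) = F \oplus (F^{\vee} \otimes \Lh)
\]
be the associated hyperbolic symplectic bundle. The group $GW^-(X,\Lh)$ is generated by the isomorphism classes of symplectic bundles, subject to the relations
\[
[V \perp V'] = [V] + [V'] \quad \text{and} \quad [V] = [F^{\perp}/F] + [H(F)]
\]
for isotropic $F \subset V$. For $\Lh = \Oh$ we write $GW^-(X)$. If $F' \subset F$ is a subbundle, then the reduction of $H(F)$ along $F'$ is $H(F/F')$. Hence $H$ induces a homomorphism $K_0(X) \to GW^-(X,\Lh)$.

We set $h(a) = [H(\Oh(-a))]$. The Koszul complex of $n+1$ sections of $\Oh(1)$ without common zero shows that $([\Oh(-1)]-1)^{n+1}=0$ in $K_0(X)$. By \eqref{Lambda}, the assignment $\delta_a \mapsto h(a)$ therefore defines a homomorphism
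\[
h \colon \Lambda \to GW^-(X,\Lh).
\]
The rank of $h(\lambda)$ is $2\lambda(1)$.

\begin{lemma}\label{start}
Let $\xi \in GW^-(X,\Lh)$ be a class of rank $2r \ge n-1$. Then $\xi = [V] + h(\lambda)$ for a symplectic bundle $V$ of rank $2r$ and some $\lambda \in \Lambda_0$.
\end{lemma}
\begin{proof}
We write $\xi = [V_1]-[V_2]$. Let $\overline{V}_2$ be $V_2$ with the opposite pairing. Reduction along the diagonal gives $[V_2]+[\overline{V}_2] = [H(V_2)]$. We choose an exact sequence
\[
0 \to F \to \Oh(-a)^{\oplus N} \to V_2 \to 0.
\]
Then $\xi = [V_1 \perp \overline{V}_2 \perp H(F)] - Nh(a)$. Thus $\xi$ is congruent modulo $h(\Lambda)$ to the class of a symplectic bundle $V$. After adding copies of $H(\Oh)$, we may assume that the rank of $V$ is at least $2r$.

If the rank is at least $2r+2$, then it is greater than $n$, and $V$ has a subbundle $\Oh(-\gamma)$ for large $\gamma$. Reduction along this subbundle lowers the rank by two and changes the class by $-h(\gamma)$. Repeating this, we arrive at rank $2r$. Comparing ranks shows that the resulting $\lambda$ lies in $\Lambda_0$.
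\end{proof}

\subsection{Exchanging a hyperbolic plane}

We fix $m_0 \ge 1$ such that $\Lh(m)$ and $\Lh^{-1}(m)$ are globally generated for all $m \ge m_0$. The important point in the next lemma is the linear bound.

\begin{lemma}\label{exchange}
Let $V$ be a symplectic bundle of rank $2r \ge n$. Let $\alpha \ge 0$ and $\gamma \ge m_0$ be integers such that $V(\gamma)$ is globally generated. Then there is a symplectic bundle $V'$ of rank $2r$ such that
\[
[V'] = [V] + h(\alpha) - h(\gamma)
\]
and such that $V'(m)$ is globally generated for all $m \ge 4\max(\alpha,\gamma)$.
\end{lemma}
\begin{proof}
Consider the symplectic bundle
\[
W = V \perp H(\Oh(-\alpha)) = V \oplus \Oh(-\alpha) \oplus \Lh(\alpha).
\]
The summand $V(\gamma) \oplus \Lh(\alpha+\gamma)$ of $W(\gamma)$ is globally generated of rank $2r+1>n$. Hence it has a nowhere vanishing section, which defines a subbundle $F = \Oh(-\gamma)$ of $W$. The reduction $V' = F^{\perp}/F$ has the required rank and class.

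Pairing with the section gives a surjection $W \to \Lh(\gamma)$ with kernel $F^{\perp}$. Its Koszul complex is exact, so we obtain a surjection
\begin{equation}\label{koszul}
\textstyle\bigwedge^2 W \otimes \Lh^{-1}(-\gamma) \to F^{\perp}.
\end{equation}
Let $q = \max(\alpha,\gamma)$. Then $W(q)$ is globally generated. The twist of the source of \eqref{koszul} by $\Oh(4q)$ is $\bigwedge^2(W(q)) \otimes \Lh^{-1}(2q-\gamma)$. It is globally generated since $2q - \gamma \ge m_0$. Hence so is its quotient $V'(4q)$.
\end{proof}

\subsection{Weighted 't Hooft bundles}

Now let $X = \Pro^{2r+1}$ over $\C$ and $\Lh = \Oh$. If all the $\alpha_i$ are zero and $b=1$, then the following construction gives 't Hooft instanton bundles in the sense of Ottaviani \cite{ottaviani}. For $k=1$ it gives generalized null correlation bundles. The construction works for arbitrary weights without change, and we include the argument.

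\begin{lemma}\label{thooft}
Let $k \ge 0$ and $b \ge 1$ be integers, and let $\alpha_1, \ldots, \alpha_{k+r}$ be integers in $[0,b]$. Then there is a symplectic bundle of rank $2r$ on $\Pro^{2r+1}$ whose class is
\[
h(\alpha_1) + \cdots + h(\alpha_{k+r}) - k\,h(b).
\]
\end{lemma}
\begin{proof}
We choose linear forms $\ell_i, \ell_i'$, for $1 \le i \le k+r$, in general position. Let $W$ be the orthogonal sum of the bundles $H(\Oh(-\alpha_i))$. Let $v_i$ be the section $(\ell_i^{\,b-\alpha_i}, (\ell_i')^{b+\alpha_i})$ of the $i$th summand of $W(b)$. These sections are pairwise orthogonal. Any $2r+2$ of the linear forms have no common zero. Hence at most $r$ of the $v_i$ vanish at any given point.

Let $U \subset \C^{k+r}$ be the $k$-dimensional subspace obtained by evaluating the polynomials of degree less than $k$ at $k+r$ distinct points. Every nonzero vector in $U$ has at least $r+1$ nonzero coordinates. Therefore the map
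\[
U \otimes \Oh(-b) \to W, \quad (u_i) \mapsto \sum_i u_iv_i,
\]
is injective on every fiber. Its image is an isotropic subbundle $F \cong \Oh(-b)^{\oplus k}$, and $F^{\perp}/F$ is the desired bundle.
\end{proof}

\section{Algebraic structures on symplectic bundles}

We can now combine the results of the previous two sections. We first recall what topology predicts.

\subsection{The topological classification}

In this subsection $X$ is a smooth connected projective complex variety of dimension $n$, and $\Lh=\Oh$. A topological symplectic bundle is a complex vector bundle on $X(\C)$ with a continuous perfect alternating pairing. We call it \emph{algebraic} if it is isomorphic, as a symplectic bundle, to one which comes from an algebraic symplectic bundle.

The compact group $\Sp(r)$ is a maximal compact subgroup of $\Sp_{2r}(\C)$. Hence topological symplectic bundles of rank $2r$ correspond to quaternionic bundles of quaternionic rank $r$, and $H(F)$ corresponds to the quaternionification of $F$. Topologically, an isotropic subbundle $F$ splits off an orthogonal summand $H(F)$. This gives the homomorphism $GW^-(X) \to KSp^0(X)$ in \eqref{square}. We also write $h$ for its composite with $h\colon \Lambda \to GW^-(X)$.

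The fiber $\Sp/\Sp(r)$ of $B\Sp(r) \to B\Sp$ is $(4r+2)$-connected, and $X(\C)$ has real dimension $2n$. Hence, for $2r \ge n-1$, topological symplectic bundles of rank $2r$ correspond bijectively to the classes of rank $2r$ in $KSp^0(X)$.

The following fact is contained in Fujii's computations \cite{fujii}. We recall the argument.

\begin{lemma}\label{generation}
The map $h \colon \Lambda \to KSp^0(\Pro^n)$ is surjective.
\end{lemma}
\begin{proof}
The group $K^0(\Pro^n)$ is generated by line bundles. By the exact Bott sequence
\[
K^0(\Pro^n) \to KSp^0(\Pro^n) \to KSp^{-1}(\Pro^n),
\]
it suffices to show that the last group is zero. In the Atiyah-Hirzebruch spectral sequence, the only terms which contribute to it are the groups $H^{d}(\Pro^n;\Z/2)$ with $d \equiv 4 \bmod 8$. Each of them is killed by the differential $H^{d-2}(\Pro^n;\Z) \to H^d(\Pro^n;\Z/2)$, which is reduction modulo two followed by $Sq^2$. Indeed, its source is generated by an odd power of the hyperplane class, so it is surjective.
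\end{proof}

\subsection{Bundles of rank at least the dimension}

\begin{theorem}\label{mainthm}
Let $X$ be a connected projective scheme of dimension $n\ge 1$ over an infinite field, and let $\Lh$ be a line bundle on $X$. Then every class in $GW^-(X,\Lh)$ of rank at least $n$ is the class of a symplectic bundle.
\end{theorem}
\begin{proof}
Let $\xi$ be a class of rank $2r \ge n$. By Lemma \ref{start}, we can write $\xi = [V_0] + h(\lambda)$ with $V_0$ of rank $2r$ and $\lambda \in \Lambda_0$. We choose $M \ge m_0$ such that $V_0(M)$ is globally generated. By Proposition \ref{separated}, there is a separated sequence $(\alpha_1,\gamma_1), \ldots, (\alpha_s,\gamma_s)$ with entries at least $M$ such that $\lambda = \sum_j (\delta_{\alpha_j} - \delta_{\gamma_j})$.

The bundle $V_0(\gamma_1)$ is globally generated. Suppose that we have constructed a symplectic bundle $V_{j-1}$ of rank $2r$ such that $V_{j-1}(\gamma_j)$ is globally generated. Lemma \ref{exchange} yields a symplectic bundle $V_j$ of rank $2r$ with
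\[
[V_j] = [V_{j-1}] + h(\alpha_j) - h(\gamma_j).
\]
If $j<s$, then $V_j(\gamma_{j+1})$ is globally generated, because $\gamma_{j+1} \ge 4\max(\alpha_j,\gamma_j)$. Hence we can continue, and after $s$ steps we obtain $[V_s] = [V_0]+h(\lambda) = \xi$.
\end{proof}

Recall that a variety is \emph{cellular} if it has a filtration by closed subvarieties whose successive differences are affine spaces.

\begin{cor}\label{topcor}
Let $X$ be a smooth connected projective complex variety of dimension $n\ge 1$, and let $E$ be a topological symplectic bundle of rank at least $n$ on $X$. Then $E$ is algebraic if and only if its class lies in the image of $GW^-(X) \to KSp^0(X)$. If $X = \Pro^n$, or more generally if $X$ is cellular, then $E$ is always algebraic.
\end{cor}
\begin{proof}
The condition is clearly necessary. If the class of $E$ is the image of $\xi$, then $\xi=[V]$ by Theorem \ref{mainthm}. Since we are in the stable range, $V$ is topologically isomorphic to $E$. For $X=\Pro^n$, the map $GW^-(X) \to KSp^0(X)$ is surjective by Lemma \ref{generation}. For a smooth cellular complex variety, it is an isomorphism by the theorem of Zibrowius \cite{zibrowius}, where the two groups are denoted by $GW^2(X)$ and $KO^4(X)$.
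\end{proof}

\begin{remark}
Let $X$ be as in the corollary and suppose that $2r \le n-2$. Let $\theta = c_1(\Oh(1))$. The class $(r+1)h(1) - h(0)$ has rank $2r$ and total Chern class $(1-\theta^2)^{r+1}$. Its Chern class $c_{2r+2}$ is nonzero, so it is not the class of a bundle. Hence, for even $n$, every class of rank $2r$ in $GW^-(X)$ is the class of a symplectic bundle if and only if $2r \ge n$.
\end{remark}

\subsection{Bundles of corank one on projective space}

Finally, let $n=2r+1 \ge 3$ and $X = \Pro^n$. For a class $\xi \in KSp^0(\Pro^n)$, we define numbers $p_1(\xi), \ldots, p_r(\xi)$ by
\[
\ch(\xi) = \mathrm{rank}(\xi) + \sum_{j=1}^r 2p_j(\xi)\frac{\theta^{2j}}{(2j)!}.
\]
If a bundle has Chern roots $\pm z_1\theta, \ldots, \pm z_r\theta$, then $p_j = \sum_i z_i^{2j}$. For $\lambda \in \Lambda$, we have $p_j(h(\lambda)) = \lambda(x^{2j})$.

\begin{lemma}\label{lift}
Every class in $KSp^0(\Pro^n)$ is of the form $h(\lambda)$, where the odd moments of $\lambda$ are bounded by a constant which depends only on $n$.
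\end{lemma}
\begin{proof}
By Lemma \ref{generation}, the class is $h(\lambda)$ for some $\lambda$. The elements $\delta_a - \delta_{-a}$ lie in the kernel of $h$. For $1 \le a \le r+1$, their vectors of odd moments $(2a, 2a^3, \ldots, 2a^{2r+1})$ are linearly independent. Hence they span a subgroup of finite index in $\Z^{r+1}$, and we can use them to move the odd moments of $\lambda$ into a fixed finite set.
\end{proof}

\begin{defn}
Let $\Rh \subset \R^r$ be the set of all vectors $v$ with
\begin{equation}\label{region}
v_j = u_1^{2j} + \cdots + u_{k+r}^{2j} - k\,w^{2j} \quad \text{for $1 \le j \le r$,}
\end{equation}
where $k \ge 0$ is an integer and $0 < u_1 < \cdots < u_{k+r} < w$ are real numbers.
\end{defn}

The Jacobian of \eqref{region} with respect to $u_1, \ldots, u_r$ is a nonzero multiple of a Vandermonde determinant. Hence $\Rh$ is open. It is a cone in the sense that it is stable under the dilations $(v_j) \mapsto (T^{2j}v_j)$ for $T>0$. The part with $k=0$ corresponds to Chern polynomials with distinct real roots.

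\begin{theorem}\label{corankthm}
Let $n=2r+1$, and let $\Kh \subset \Rh$ be compact. Then there is a number $T_0$ with the following property. If $E$ is a topological symplectic bundle of rank $n-1$ on $\Pro^n$ such that
\[
\left( p_1(E)/T^2, \ldots, p_r(E)/T^{2r} \right) \in \Kh
\]
for some real number $T \ge T_0$, then $E$ is algebraic.
\end{theorem}
\begin{proof}
By compactness, it suffices to consider a sequence of such bundles for which $T \to \infty$ and the rescaled vectors converge to some $v \in \Rh$, and to show that almost all of its members are algebraic. We suppress the index of the sequence and write $\xi$ for the class of $E$. All implied constants below are independent of this index. We write $v$ as in \eqref{region}. After replacing $T$ by $wT$, we may assume that $w=1$. Let $b = \lfloor T \rfloor$. Then $p_j(\xi)/b^{2j}$ converges to $v_j$.

We apply Proposition \ref{switching} with $M = b^{1-1/(2n)}$ and obtain a multiset $S$. For large $b$ we have $CM \le b$. The class
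\[
\xi_S = \sum_{d \in S} \big(h(b-d) - h(b)\big)
\]
has rank zero and satisfies
\[
|p_j(\xi_S)| \le 2j\,b^{2j-1} \sum_{d \in S} d = o(b^{2j}).
\]
Hence $p_j(\xi - \xi_S)/b^{2j}$ also converges to $v_j$. By the inverse function theorem, for large $b$ there are real numbers $u_1', \ldots, u'_{k+r}$ in $(0,1)$ such that
\[
p_j(\xi-\xi_S) = \sum_{i=1}^{k+r} (u_i'b)^{2j} - k\,b^{2j} \quad \text{for $1 \le j \le r$.}
\]
We set $\alpha_i = \lfloor u_i'b \rfloor$. Then the remaining class
\[
\zeta = \xi - \xi_S - \sum_{i=1}^{k+r} h(\alpha_i) + k\,h(b)
\]
has rank zero and satisfies $p_j(\zeta) = O(b^{2j-1})$.

By Lemma \ref{lift}, we have $\zeta = h(\lambda)$ for some $\lambda \in \Lambda_0$ with $\lambda(x^i) = O(b^{i-1})$ for $1 \le i \le n$. Let $\lambda'\in \Lambda_0$ be the image of $\lambda$ under the involution $\delta_a \mapsto \delta_{b-a}$. Since $\lambda(1)=0$, we have
\[
\lambda'(x^i) = \lambda\big((b-x)^i\big) = O(b^{i-1}).
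\]
On the other hand, $M^i \ge b^{i-1/2}$ for $i \le n$. Hence, for large $b$, Proposition \ref{switching} yields a multiset $S'$ of integers in $[0,b]$ with $|S'|=|S|$ and $\lambda' = \delta_{S'}-\delta_S$. This means that
\[
\zeta = \sum_{d \in S'} h(b-d) - \sum_{d \in S} h(b-d).
\]
Altogether we obtain
\[
\xi = \sum_{i=1}^{k+r} h(\alpha_i) + \sum_{d \in S'} h(b-d) - (k+|S'|)\,h(b).
\]
By Lemma \ref{thooft}, this is the class of an algebraic symplectic bundle of rank $2r$. Since $2r=n-1$ lies in the stable range, that bundle is topologically isomorphic to $E$.
\end{proof}

\begin{remark}
The vectors $(p_1, \ldots, p_r)$ of the classes of rank $2r$ form a lattice of full rank in $\R^r$. By Lemma \ref{lift}, each of them comes from finitely many classes, and this number is the same for all lattice points. Let us order the topological symplectic bundles of rank $n-1$ by the height $\max_j |p_j|^{1/(2j)}$. Applying Theorem \ref{corankthm} to a small closed box in $\Rh$ of height less than one, we see that the algebraic ones have positive lower density.
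\end{remark}

\begin{remark}
For $r=2$, the cone $\Rh$ contains all $v$ with $v_2 < \max(v_1,0)^2$. To see this, we set $w=1$ and $x_i=u_i^2$, and we follow a path in the cube $[0,1]^{k+2}$ for $k \ge 1$. We start at $(0,1,\ldots,1)$ and raise $x_1$ to $1$. Then we lower $x_1=x_2=x_3$ to $0$, and afterwards we lower the other coordinates to $0$. The vector $v$ moves from $(1,1)$ through $(2,2)$, $(0,-2/3)$ and $(-1,-1)$ to $(-k,-k)$, and it never vanishes. The argument of $(v_1|v_1|, v_2)$ determines $v$ up to dilation, and it moves continuously from $\pi/4$ to $-\pi+\arctan(1/k)$. The endpoints change arbitrarily little if we replace each $x_i$ by $(1-\epsilon)x_i + \epsilon\, i/(k+3)$ for small $\epsilon>0$. This makes the coordinates strictly increasing and puts them in $(0,1)$. The claim follows by letting $k$ grow.

Since $c_2=-p_1$ and $2c_4 = p_1^2-p_2$, this region is given by $2c_4 > \max(c_2,0)^2$. In particular, $\Rh$ contains $(0,-1)$. Hence, for each value of $c_2$, all topological symplectic bundles of rank four on $\Pro^5$ with sufficiently large $c_4$ are algebraic.
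\end{remark}

\begin{remark}
For $n \equiv 3 \bmod 4$, the group $KSp^0(\Pro^n)$ has torsion subgroup $\Z/2$ by \cite{fujii}. For $n=3$ it gives rise to the invariant of Atiyah and Rees. The hypothesis of Theorem \ref{corankthm} involves only the Chern classes. Thus, for the Chern classes covered by the theorem, both topological symplectic bundles of rank $n-1$ are algebraic. Similarly, Corollary \ref{topcor} yields an algebraic symplectic bundle of rank $n+1$ whose Chern classes vanish and which is topologically nontrivial as a symplectic bundle. For $n \ge 7$, we do not know whether there is such a bundle of rank $n-1$. The proof of Theorem \ref{mainthm} does not apply in this rank. If $2r=n-1$, then the exchange in Lemma \ref{exchange} is still possible for $\alpha \le \gamma$, since all of $W(\gamma)$ is globally generated in that case, but we also need the exchanges with $\alpha > \gamma$.
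\end{remark}

\bibliographystyle{amsalpha}
\begin{thebibliography}{99}

\bibitem{abh} A.\,Asok, T.\,Bachmann, M.\,J.\,Hopkins, \emph{Algebraic vs.\ analytic: a survey}, preprint, 2026, arXiv:2607.26190.

\bibitem{afh} A.\,Asok, J.\,Fasel, M.\,J.\,Hopkins, \emph{Obstructions to algebraizing topological vector bundles}, Forum Math. Sigma 7 (2019), e6.

\bibitem{ar} M.\,F.\,Atiyah, E.\,Rees, \emph{Vector bundles on projective $3$-space}, Invent. Math. 35 (1976), 131--153.

\bibitem{bp} C.\,B\u{a}nic\u{a}, M.\,Putinar, \emph{On complex vector bundles on projective threefolds}, Invent. Math. 88 (1987), 427--438.

\bibitem{chms} L.\,Costa, N.\,Hoffmann, R.\,M.\,Mir\'o-Roig, A.\,Schmitt, \emph{Rational families of instanton bundles on $\Pro^{2n+1}$}, Algebr. Geom. 1 (2014), 229--260.

\bibitem{ein} L.\,Ein, \emph{Generalized null correlation bundles}, Nagoya Math. J. 111 (1988), 13--24.

\bibitem{fujii} M.\,Fujii, \emph{$K_O$-groups of projective spaces}, Osaka J. Math. 4 (1967), 141--149.

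\bibitem{horrocks} G.\,Horrocks, \emph{A construction for locally free sheaves}, Topology 7 (1968), 117--120.

\bibitem{oss} C.\,Okonek, M.\,Schneider, H.\,Spindler, \emph{Vector bundles on complex projective spaces}, Progress in Mathematics 3, Birkh\"auser, 1980.

\bibitem{os} C.\,Okonek, H.\,Spindler, \emph{Mathematical instanton bundles on $\Pro^{2n+1}$}, J. Reine Angew. Math. 364 (1986), 35--50.

\bibitem{ottaviani} G.\,Ottaviani, \emph{Real and complex 't Hooft instanton bundles over $\Pro^{2n+1}(\C)$}, Rend. Sem. Mat. Fis. Milano 66 (1996), 169--199.

\bibitem{schwarzenberger} R.\,L.\,E.\,Schwarzenberger, \emph{Vector bundles on algebraic surfaces}, Proc. London Math. Soc. (3) 11 (1961), 601--622.

\bibitem{wright} E.\,M.\,Wright, \emph{An easier Waring's problem}, J. London Math. Soc. 9 (1934), 267--272.

\bibitem{zibrowius} M.\,Zibrowius, \emph{Witt groups of complex cellular varieties}, Doc. Math. 16 (2011), 465--511.

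\end{thebibliography}

\end{document}
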